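\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{theorem}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theo}{\indent Theorem \newline}[section]
\newtheorem{defi}[theo]{\indent Definition\newline}
\newtheorem{rem}[theo]{\noindent Remark}
\newtheorem{prop}[theo]{\indent Proposition\newline}
\newtheorem{lemma}[theo]{\indent Lemma\newline}
\newtheorem{cor}[theo]{\indent Corollary \newline}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\ux{{\underline{x}}}
\def\uy{{\underline{y}}}
\def\GW{{\widehat{GW}}}
\def\tX{{\widetilde{X}}}
\def\tL{{\widetilde{L}}}
\def\tom{{\widetilde{\omega}}}

\begin{document}

\title{Open Gromov-Witten invariants of arbitrary Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\let\thefootnote\relax
\footnotetext{Keywords: holomorphic discs, Gromov-Witten invariants, wall-crossing.}
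\footnotetext{AMS Classification : 53D45, 53D12.}}

{\bf Abstract:}

A theorem of Welschinger states that the signed number of $J$-holomorphic discs with null-homologous boundary on an orientable Lagrangian surface, subject to point conditions, is an invariant. We show that this holds with one boundary point and fails for every larger odd number of them. We then correct the count by adding trees of discs weighted by winding numbers. For Lagrangian spheres and real projective planes, this gives numerical invariants in every class. For any closed connected Lagrangian surface, orientable or not, the generating series of the corrected counts is invariant up to a change of variables. We assume neither an involution nor monotonicity.

\section*{Introduction}

Throughout, $(X,\omega)$ is a closed connected symplectic four-manifold and $L \subset X$ is a closed connected Lagrangian surface, with Maslov class $\mu$. Choose $d \in H_2(X,L;\Z)$, distinct points $\ux = (x_1,\dots,x_r)$ of $L$ and distinct points $\uy = (y_1,\dots,y_s)$ of $X \setminus L$, where $r+2s = \mu(d)-1$. A generic tame almost-complex structure $J$ admits finitely many discs $D$ of class $d$ through these points. Writing $m(D) \in \Z/2\Z$ for the intersection number of the interior of $D$ with $L$, we put
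$$N_d^r(\ux,\uy,J) = \sum_D (-1)^{m(D)}.$$
The main theorem of \cite{Wels4} asserts that this number is independent of $\ux$, $\uy$ and $J$ when $L$ is orientable and $\partial d = 0 \in H_1(L;\Z)$. Note that $r$ is then odd. For non-orientable surfaces, \cite{Wels4} only has a statement modulo two on the projective plane. Our aim is to remove both hypotheses. It turns out that the statement itself must first be changed (see \S\ref{subsecnaive}).

\begin{theo}
\label{theonaive}
1) If $L$ is orientable, $\partial d=0$ and $r=1$, then $N_d^r(\ux,\uy,J)$ is independent of the points and of the generic structure $J$.

2) On the real sphere of the quadric ellipsoid, there is a class $d$ for which $N_d^3(\ux,\uy,J)$ takes both values $0$ and $2$, on open sets of choices.

3) For every odd $r \geq 3$, the torus $\R P^1 \times \R P^1 \subset \C P^1 \times \C P^1$ carries a class $d$ with $\partial d = 0$ for which $N_d^r(\ux,\uy,J)$ is not invariant.
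\end{theo}

The error lies in the last assertion of Proposition 2.10 of \cite{Wels4}. When a disc breaks into two, each crossing of the two boundaries can be smoothed on one side of the wall. This side is not determined by the sign of the crossing alone. It also switches each time the crossing moves past a boundary constraint of the component of index $-1$.

In \S\ref{subsectrees} we define a corrected count
$$\GW{}^r_d = N_d^r + \hbox{(weighted number of trees of at least two discs)} \in \Z[1/2].$$
In such a tree, each point $x_i$ either lies on one of the discs or labels an edge. An edge joining $D$ to $D'$ has weight $-\frac12 a_i(D)a_i(D')$, where $a_i$ is twice a winding number around $x_i$. When $L$ is orientable, we take $J$ standard near $x_1$ and first blow up this point. Our main results are the following (see Theorem \ref{theomain} and Corollary \ref{cornum}).

\begin{theo}
\label{theointro1}
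If $L$ is a sphere or a real projective plane, then for all $d$ and $r$ the number $\GW{}^r_d$ is independent of the points and of the generic structure $J$.
\end{theo}

\begin{theo}
\label{theointro2}
For every $L$, orientable or not, the generating series $F$ of the corrected counts, over all classes $d$, is independent of all choices up to a change of variables in the directions of $H^1(L;\Q)$. In particular, its critical values are invariants of $(X,\omega,L)$.
\end{theo}

When $L$ is fixed by an antisymplectic involution, we recover the invariants of \cite{WelsInvent}, see Proposition \ref{propreal}. When $b_1(L)>0$, we do not claim that the individual coefficients of $F$ are invariant. Some change of variables is unavoidable there, since counts of Maslov two discs on a torus already jump, see \cite{Auroux}.

The closest earlier result is due to Kosloff and Solomon \cite{KosSol}. Using non-commutative bounding cochains, in the line of \cite{SolTuk}, they define real-valued invariants of even-dimensional orientable Lagrangians which are rational cohomology spheres or are fixed by a suitable involution. They work under regularity assumptions on all moduli spaces, which virtual techniques are meant to remove, compare \cite{HirHug}. Invariants of non-orientable Lagrangians are proposed as future work both there and by Kedar and Solomon \cite{KedSol}, who construct the relevant $A_\infty$ algebras. We have not compared our invariants of spheres with those of \cite{KosSol} outside the real case. In dimension six, corrections by linking numbers of boundaries appear in \cite{Fuk}, \cite{Iac}, \cite{Wels6} and \cite{Chen}. The principle that a disc potential is defined up to a change of variables comes from \cite{FOOO} and \cite{Auroux}. The sign $(-1)^{m}$, the cancellation at cusps and the antennas below are taken from \cite{WelsInvent}, \cite{Wels4} and \cite{AbraBert}.

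Our method is to blow up all the points. Only discs of Maslov index one remain to be counted, and all walls come from discs of Maslov index zero. We compute the effect of such a wall when the boundary of the disc is embedded, and reduce to this case by double covers. The trees appear when the variables attached to the exceptional curves are eliminated. The first part of the paper collects what we need on pseudo-holomorphic discs. The second one defines the invariants and proves the theorems.

\section{Pseudo-holomorphic discs with boundary on a Lagrangian surface}
\subsection{Rigid discs}

Almost-complex structures are smooth and tame. Stable discs are non-constant, unmarked and taken up to reparameterization. A disc is simple if it is an injective immersion on a dense open set whose image is met by no other point of the disc. We use positivity of intersections and the adjunction formula \cite{McDSal}, together with the following results.

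\begin{itemize}
\item Gromov compactness holds for discs of bounded area in a compact set \cite{Frauen}, even if the structures converge only in $C^0$ \cite{IvashShev}.
\item The image of a non-constant disc is a finite union of simple discs, and its class is a combination of their classes with positive integer coefficients \cite{KwonOh}, \cite{Laz}.
\item Simple discs have index $\mu-1$ and simple spheres have index $2c_1-2$. Their moduli spaces, and conditions on their jets, are made transverse by perturbing $J$ in any open set which they meet \cite{McDSal}, \cite{Barraud}.
\item A real Cauchy-Riemann operator on a line bundle of Maslov index $-1$ over the disc is invertible \cite{HLS}.
\item Near a genus zero stable map without automorphisms whose linearized operator is onto, the space of stable maps is a topological manifold of the expected dimension, see Appendix B of \cite{Pardon}.
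\end{itemize}

In this paragraph $r$ and $s$ are arbitrary. A $J$-holomorphic disc is {\it rigid} if, for some sets of indices $I$ and $K$, its boundary contains the $x_i$ with $i \in I$, its image contains the $y_j$ with $j \in K$, and its Maslov index is $1+|I|+2|K|$. We say that $J$ is {\it regular} if every stable disc satisfying such incidence conditions, with Maslov index at most $1+|I|+2|K|$, is an immersed rigid disc which meets these points once and avoids the other ones. Rigid discs are then automatically transverse, and finite in number below any given area.

A generic $J$ is regular. Indeed, decompose such a stable disc into simple pieces. Generically, the Maslov index of each piece exceeds the number of conditions that it satisfies by at least one for a disc and two for a sphere, the $y_j$ counting twice. Hence there is a single piece, which is a disc of multiplicity one and index zero. It is then generically immersed and has no further incidence.

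\begin{lemma}
\label{lemmaapprox}
Let $J$ be regular and $A>0$. Let $J^n$ be bounded in $C^1$, converge to $J$ in $C^0$, and converge in $C^1$ on compact subsets of $X \setminus (L \cup \uy)$. For large $n$, the rigid discs of area at most $A$ for $J^n$ are in bijection with those for $J$, to which they converge in $C^1$. The bijection preserves classes, incidences and $m$.
\end{lemma}

{\bf Proof:}

By regularity, a Gromov limit of rigid $J^n$-discs is a rigid $J$-disc $u$. There is thus no bubbling, and the convergence is $C^1$ by elliptic estimates, the $J^n$ being uniformly Lipschitz. Fix the marked points on the source and let its conformal structure vary. The rigid discs near $u$ are then the zeros of a $C^1$ map from a $W^{1,p}$ space to an $L^p$ space, $p>2$, whose differential for $J$ is invertible at $u$. At a nearby map $v$, the differentials for $J^n$ and $J$ differ by at most a constant times
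$$\Vert J^n-J \Vert_{C^0} + \big\Vert \, |\nabla(J^n-J)|(v) \, |dv| \, \big\Vert_{L^p}.$$
This tends to zero as $n \to \infty$ and $v \to u$, because $u^{-1}(L \cup \uy)$ has measure zero. The inverse function theorem gives exactly one zero near $u$. Finally, an immersed holomorphic disc leaves $L$ transversally along its boundary, so that $m$ is constant under $C^1$-small deformations. $\square$

\subsection{Blowing up the constraints}
\label{subsecblowup}

We say that $J$ is {\it standard near} $x \in L$ if some $J$-holomorphic chart at $x$ takes $L$ to $\R^2 \subset \C^2$. We call $J$ {\it standard} if it is integrable near $L \cup \uy$ and $L$ is the fixed locus of an antiholomorphic involution of one of its neighborhoods.

\begin{lemma}
\label{lemmapath}
Let $(\ux_0,\uy_0,J_0)$ and $(\ux_1,\uy_1,J_1)$ be two sets of choices. After pulling back by an isotopy of $(X,L)$, they have the same points $\ux,\uy$ and are joined by a path $(\omega_t,J_t)$, with $[\omega_t] = [\omega] \in H^2(X,L;\R)$, having the following property. There are paths $J^n_t$ converging uniformly to $J_t$, standard and independent of $t$ near $L \cup \uy$, such that $J^n_0$ and $J^n_1$ converge as in Lemma \ref{lemmaapprox}. If $J_0$ and $J_1$ are standard near $x_1$, we may take $J_0^n = J_0$ and $J_1^n=J_1$ on a fixed neighborhood of $x_1$.
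\end{lemma}

{\bf Proof:}

Join the two sets of choices by a path. Let $Y$ be the disjoint union of a complexification of $L$ and of $s$ balls of $\C^2$. Choose an isotopy $\psi_t$ of $L$ which follows the points $\ux_t$. Extend it to embeddings into $X$ of a neighborhood in $Y$ of $L$ and of the centers, which send the centers to $\uy_t$ and whose differentials are complex linear for $J_t$ along $L$ and at the centers. Under the last hypothesis, take $\psi_0$ and $\psi_1$ holomorphic near the first point. The structure induced by $\psi_t$ agrees with $J_t$ along $L \cup \uy_t$. We interpolate between the two at distances of order $1/n$ from this set. Finally, we extend $\psi_t \circ \psi_0^{-1}$ to an isotopy of $(X,L)$ and pull everything back. $\square$\\

Tameness is an open condition. Cutting the path into short pieces, we may therefore assume that $\omega_t = \omega$. Fix a metric on $X$. There is a constant $C$, independent of $n$, such that
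\begin{equation}
\label{eqtame}
|v|^2+|Jv|^2 < C \, \omega(v,Jv) \quad \hbox{for } v \neq 0
\end{equation}
for all these structures. Integrating closed two-forms which vanish on $L$, we see that the class of any non-constant curve holomorphic for such a structure belongs to
$$\Sigma_+ = \{ d \in H_2(X,L;\Z) \; \vert \; \omega(d)>0, \ \Vert d \Vert \leq C \omega(d) \},$$
for a suitable norm on $H_2(X,L;\R)$. This set is closed under addition and has finitely many elements below any given area.

Now fix $n$. Let $U$ be a thin neighborhood of $L \cup \uy$ on whose closure the structure is standard and fixed, and $\omega$ has a primitive vanishing on $L$. Let $\pi : (\tX,\tL) \to (X,L)$ be the blow-up at $\ux \cup \uy$. We denote by $E_i$ the exceptional curve over $x_i$. The circle $e_i = E_i \cap \tL$ cuts it into two hemispheres.

Choose closed forms $\rho_i$, $\rho'_j$ supported near the exceptional curves over $x_i$, $y_j$, positive on them and of integral one, the $\rho_i$ being anti-invariant under the involution. For small $\epsilon$, the form $\tom = \pi^*\omega + \epsilon(\sum \rho_i + \sum \rho'_j)$ tames the lifted structures and vanishes on $\tL$. A class $\beta \in H_2(\tX,\tL;\Z)$ has a {\it degree} $\deg \beta = \pi_*\beta$ and {\it multiplicities} $k_i(\beta) = -2\int_\beta \rho_i$ and $l_j(\beta) = -\int_\beta \rho'_j$. We have
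$$\mu(\beta) = \mu(\deg \beta) - \sum_i k_i(\beta) - 2 \sum_j l_j(\beta).$$
The hemispheres of $E_i$ have $\mu=1$, $k_i=-1$ and $m=0$. For a holomorphic disc not contained in an exceptional curve, $l_j \geq 0$ counts the passages through $y_j$, and $k_i \geq 0$ counts the boundary passages through $x_i$ plus twice the interior ones. Thus rigid discs correspond to discs of Maslov index one with multiplicities in $\{0,1\}$, and this correspondence preserves $m$.

\subsection{Generic paths}

A {\it model} is a local diffeomorphism $p : M \to \tX$ together with a union $\Lambda$ of components of $p^{-1}(\tL)$. Classes and discs of $(M,\Lambda)$ inherit through $p$ an area, measured with $\tom$, a Maslov index, a degree, multiplicities and the index $m$. Let ${\cal J}(M)$ be the space of structures which equal the fixed one over $\overline U$ and satisfy (\ref{eqtame}) elsewhere. A curve lying over $\overline U$ is mapped into an exceptional curve, by exactness. The other curves meet the region where the structure may be perturbed.

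\begin{lemma}
\label{lemmageneric}
A generic path $(J_t)$ in ${\cal J}(M)$ has the following properties.

1) The simple discs of Maslov index one form a one-dimensional manifold. They are immersed, except for a discrete set of discs with a single ordinary cusp, located on the boundary.

2) For each $t$ there is at most one simple disc $B$ of Maslov index zero, and there is none outside a countable set of times. When $B$ exists, it is immersed and $\partial B$ has only transverse double points. Every simple $J_t$-disc $D$ of Maslov index one is then immersed, and $\partial D$ crosses $\partial B$ transversally, away from the double points of both.

3) A stable $J_t$-disc with $\mu \leq 1$ has Maslov index zero or one. In the second case one of its components, called the main one, is a simple disc of Maslov index one. In both cases all other non-constant components are branched covers of $B$.
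\end{lemma}

{\bf Proof:}

Simple discs with $\mu<0$ and simple spheres with $c_1 \leq 0$ have index at most $-2$, so they do not occur. A boundary cusp has codimension one, while a non-ordinary cusp, an interior cusp or two cusps have codimension at least two. This gives 1).

Tangencies of high order have high codimension. Since curves are analytic near $\Lambda$ and extend by reflection, it follows that a simple disc with $\mu \leq 1$ is injective outside a finite set and that its interior meets $\Lambda$ in a finite set. If two such discs have an open set in common, the frontier of this set in the interior of either one is finite, so the discs coincide. Hence distinct discs can be perturbed independently, the hemispheres being regular and left fixed. In particular, $B$ and $D$ meet in a finite set. The pairs $(t,B)$ and the triples $(t,B,D)$ form zero-dimensional manifolds, and each phenomenon excluded in 2) imposes a further condition. This gives 2).

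For 3), decompose the stable disc into simple pieces. These are copies of $B$ and at most one disc $D$ of Maslov index one, taken once. By the finiteness statements above, each non-constant component lifts, away from a finite set and hence everywhere, to the source of $B$ or of $D$. This lift is holomorphic and sends boundary to boundary, so it is a branched cover. $\square$\\

The next lemma is the content of Lemmas 2.7 and 2.8 of \cite{Wels4}. We give a short proof in our setting.

\begin{lemma}
\label{lemmacusp}
On the manifold of Lemma \ref{lemmageneric}, 1), the time $t$ is a local coordinate and $m$ is locally constant near an immersed disc. At a cuspidal disc, $t$ has a non-degenerate extremum and $m$ takes different values on the two sides.
\end{lemma}

{\bf Proof:}

The first assertion follows from automatic transversality. Let $\lambda \mapsto (u_\lambda,t(\lambda))$ be a local parameterization with $u_0$ cuspidal. In real holomorphic coordinates near the cusp, with $\Im z \geq 0$, we may write
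$$u_\lambda(z) = (f(\lambda)+z^2, g_\lambda(z)), \qquad g_0(z) = z^3+O(z^4).$$
Put $\eta(\lambda) = g'_\lambda(0)$. Let $\theta$ be a meromorphic vector field on the disc, tangent to the boundary, whose only pole is a simple one at the cusp. Then $du_0(\theta)$ is a non-trivial infinitesimal deformation with $\dot t=0$, so it spans the tangent line at $\lambda=0$. After rescaling $\lambda$, we get $\dot t(0)=0$, $\dot f(0)=2$ and $\dot\eta(0)=3$.

The form $\dot u_\lambda \wedge du_\lambda$ is a section of $T^*\Delta \otimes u_\lambda^*\det_\C TM$, where $\Delta$ is the source. This bundle has Maslov index $-1$ and is the normal bundle away from the cusp. Near the boundary, where $J_t$ is integrable, the normal operator is its Dolbeault operator. The normal operator thus extends over the cusp as a continuous family of invertible operators. Differentiating the Cauchy-Riemann equation gives $\dot u_\lambda \wedge du_\lambda = \dot t \, \nu_\lambda$, with $\nu_\lambda$ continuous in $\lambda$. At $z=0$ this reads $\dot f \eta = \dot t \, \nu_\lambda(0)$, which forces $\ddot t(0) \neq 0$.

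Near the cusp, the interior of $u_\lambda$ meets $\R^2$ at the points $z=i\zeta$, $\zeta>0$, where $\eta \zeta - \zeta^3(1+o(1))=0$. There is one such point if $\eta>0$ and none if $\eta<0$. $\square$

\section{Open Gromov-Witten invariants of Lagrangian surfaces}
\subsection{Trees of discs}
\label{subsectrees}

Suppose first that $L$ is not orientable and that $J$ is regular. For each $i$, choose an orientation-reversing smooth loop $\gamma_i$ in $L$ which passes once through $x_i$ and avoids the other points of $\ux$. Choose a co-orientation of $\gamma_i \setminus \{x_i\}$. For a disc $D$ avoiding $x_i$, let $a_i(D) \in \Z$ be the algebraic intersection number of $\partial D$ with $\gamma_i$. On the projective plane, this is just the class of $\partial D$ in $H_1(L \setminus \{x_i\};\Z) \cong \Z$.

\begin{defi}
A tree of discs $T$ is a finite tree with a rigid disc $D_v$ at each vertex $v$ and an index $i(e)$ on each edge $e$. We require that each of the points $x_i$, $y_j$ be used at most once, where a point is used when it lies on some $D_v$ or when it is $x_{i(e)}$ for some edge $e$. The weight of $T$ is
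$$w(T) = \frac{1}{|\mathrm{Aut}\, T|} \prod_v (-1)^{m(D_v)} \prod_{e=\{v,v'\}} \Big( -\frac12 \, a_{i(e)}(D_v) \, a_{i(e)}(D_{v'}) \Big).$$
\end{defi}

The edges have distinct labels, so $|\mathrm{Aut}\, T| \leq 2$. Let $d(T)$ be the total class of the discs, and let $I(T)$, $K(T)$ index the points used. Let ${\cal R}$ be the ring of series in monomials $q^d$, $d \in H_2(X,L;\Z)$, $\omega(d) \geq 0$, with finitely many terms below any given area and with coefficients in $\Q[\sigma_i,\tau_j]/(\sigma_i^2,\tau_j^2)$. We set
$$F = \sum_T w(T) \, q^{d(T)} \prod_{i \in I(T)} \sigma_i \prod_{j \in K(T)} \tau_j \in {\cal R}.$$

Suppose now that $L$ is orientable and $r \geq 1$. We take $J$ standard near $x_1$ and blow up this point, which makes the surface non-orientable. For generic such $J$ the lifted structure is regular for $x_2,\dots,x_r,\uy$. We define $F$ by the same formula in the blow-up, $d(T)$ being the total degree in $H_2(X,L;\Z)$. There is then no variable $\sigma_1$. The two hemispheres over $x_1$ are among the rigid discs.

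In both cases, when $r+2s = \mu(d)-1$, we denote by $\GW{}^r_d \in \Z[1/2]$ the coefficient in $F$ of $q^d$ times the product of all the variables $\sigma_i,\tau_j$. The trees with one vertex contribute exactly $N^r_d$ to it. In the orientable case, this is because their multiplicity at $x_1$ is forced to be one.

For $c \in H^1(L;\Q)$, let $\partial_c$ be the derivation of ${\cal R}$ which kills $\sigma_i,\tau_j$ and satisfies $\partial_c q^d = \langle c,\partial d \rangle q^d$. A {\it change of variables} is an automorphism $\exp(\sum_k f_k \partial_{c_k})$, where the sum is finite and the $f_k \in {\cal R}$ involve only classes of positive area. These automorphisms form a group.

\begin{theo}
\label{theomain}
Let $L$ be any closed connected Lagrangian surface in a closed symplectic four-manifold. Fix $r$ and $s$, with $r \geq 1$ if $L$ is orientable. The series $F$ associated with any two choices of points, of co-oriented loops and of regular structures as above differ by a change of variables.
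\end{theo}

We draw some consequences first and prove the theorem in \S\S\ref{subsecwall}--\ref{subsecproof}.

\begin{cor}
\label{cornum}
If $L$ is a sphere or a real projective plane, $\GW{}^r_d$ is independent of all choices, and unchanged under deformations of $\omega$ for which $L$ stays Lagrangian. If $L$ is a projective plane and $r=0$, it is the integer $N^0_d$, whose absolute value bounds the number of discs from below.
\end{cor}

{\bf Proof:}

Here $H^1(L;\Q)=0$, so the only change of variables is the identity. The count depends on $\omega$ only through $J$, which remains tame for nearby forms. When $r=0$ the trees have no edges. $\square$\\

For instance, take $\R P^2 \subset \C P^2$, $r=1$ and $s=2$. The points $y_1,y_2$ lie on two half-lines $D_1,D_2$, whose boundaries cut $\R P^2$ into two regions. The number of half-conics through $x_1,y_1,y_2$ is $1$ or $0$ according to the region containing $x_1$, and $a_1(D_1)a_1(D_2)$ is respectively $1$ or $-1$. The invariant is $1/2$ in both cases.

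For general $L$, numbers are extracted as follows. Let $\mathbb{K}$ be the field of complex Novikov series in a variable $\hbar$ with real exponents. Let $S=\mathbb{K}[\sigma_i,\tau_j]/(\sigma_i^2,\tau_j^2)$, and let $S_+$ be the set of its elements whose value at $\sigma=\tau=0$ has positive valuation. Given a character $\rho : H_2(X,L;\Z) \to \C^*$, the substitution $q^d = \rho(d) e^{\langle b,\partial d \rangle} \hbar^{\omega(d)}$ turns $F$ into a function $F_\rho$ of $b \in H^1(L;\Z) \otimes S_+$.

\begin{cor}
\label{corcrit}
The set of critical values of $F_\rho$ is independent of all choices. Consider the first coefficient of $F_\rho \vert_{\sigma=\tau=0}$, in powers of $\hbar$, which depends on $b$. If it has a non-degenerate critical point at $b=0$, this set is a single element of $S$, whose coefficients are thus numerical invariants.
\end{cor}

{\bf Proof:}

A change of variables acts by an invertible substitution of $b$, which preserves critical values. Under the second hypothesis, Hensel's lemma gives a unique critical point at $\sigma=\tau=0$, which lifts uniquely since $\sigma_i$ and $\tau_j$ are nilpotent. $\square$\\

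This applies, for example, to the Clifford torus of $\C P^2$ with $\rho=1$, where the coefficient in question is $e^{b_1}+e^{b_2}+e^{-b_1-b_2}$.

\begin{prop}
\label{propreal}
Let $L$ be a sphere or a projective plane which is a component of the fixed locus $\R X$ of an antisymplectic involution $c_X$, and let $r \geq 1$. The invariant of \cite{WelsInvent} counting real rational curves of class $e$ through $r$ points of $L$ and $s$ conjugate pairs equals
$$\chi^e_r(L) = 2^{s-1} \sum_{d \; \vert \; d-(c_X)_*d=e} (-1)^{d \circ [\R X \setminus L]} \, \GW{}^r_d.$$
\end{prop}

{\bf Proof:}

Take a generic real $J$, standard near $x_1$ if $L$ is a sphere. Stable discs double to real stable rational curves. Hence the genericity results of \cite{WelsInvent}, applied in the blow-up at $x_1$ if $L$ is a sphere, show that $J$ is regular for each of the $2^s$ choices $\uy'$ of one point in every pair. Sum the signed counts over $d$ and $\uy'$. By Corollary \ref{cornum}, the result is $2^s$ times the sum in the statement.

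The trees with one vertex contribute $2\chi^e_r(L)$, since each real curve has two halves. For the other trees, number the vertices in all possible ways, and replace the disc at the first leaf by its conjugate, changing $\uy'$ accordingly. This involution preserves $e$ and the signs, and reverses the boundary of that disc. It therefore changes the sign of the weight, and these trees cancel. $\square$

\begin{rem}
{\rm Lemma 2.4 of \cite{Wels4} states this formula for spheres with $N^r_d$ in place of $\GW{}^r_d$, and deduces that $2^{s-1}$ divides $\chi^e_r$. By Theorem \ref{theonaive} that proof does not stand. We neither prove nor disprove the divisibility here.}
\end{rem}

\subsection{Walls}
\label{subsecwall}

We work in the setting of \S\ref{subsecblowup} and fix a bound $A$ on areas. For a model $M$, let $R(M)$ be the rational algebra spanned by the $q^\beta$, $\beta \in H_2(M,\Lambda;\Z)$, $\tom(\beta) \geq 0$, modulo those of area greater than $A$.

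Consider the pairs $(\beta,\gamma)$, where $\gamma$ is a loop in $\Lambda$ representing $\partial\beta$, equipped with an orientation of $\gamma^*T\Lambda$, such that
$$\mu(\beta)=0, \quad \tom(\beta)>0, \quad \deg\beta \in \Sigma_+, \quad k_i(\beta) \geq 0, \quad l_j(\beta) \geq 0,$$
and such that $p \circ \gamma$ avoids $e_i$ whenever $k_i(\beta)=0$. Intersection with $\gamma$ defines a class $c_\gamma \in H^1_c(\Lambda;\Q)$. Let $\mathfrak{g}(M) \subset R(M) \otimes H^1_c(\Lambda;\Q)$ be spanned by the elements $q^\beta \otimes c_\gamma$. We write them $q^\beta\partial_{c_\gamma}$, since they act as derivations as before. The bracket is
$$[q^\beta\partial_c,q^{\beta'}\partial_{c'}] = q^{\beta+\beta'}\big( \langle c,\partial\beta' \rangle \partial_{c'} - \langle c',\partial\beta \rangle \partial_c \big).$$
Each crossing of the two loops contributes $\pm q^{\beta+\beta'}\partial_{c' \pm c}$, where the inner sign compares the two orientations at the crossing. The class $c' \pm c$ is that of the concatenated loop, as in Goldman's bracket \cite{Goldman}. So $\mathfrak{g}(M)$ is a locally nilpotent Lie algebra, and we put $G(M) = \exp \mathfrak{g}(M)$. This group also acts on $R(M')$ for any model $M'$ containing $M$ as an open subset.

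A stable disc is {\it small} if its area is at most $A$ and its Maslov index is at most one. A compact set is {\it isolating} if the small stable discs which it contains lie in its interior.

\begin{defi}
A system over an interval consists of finitely many models $M_\alpha$, with compact subsets $C_\alpha$ and paths $(J_t)$ in ${\cal J}(M_\alpha)$, and of a model $M_0$, the core, given as an open subset of every $C_\alpha$, on which the paths agree. For all $t$, each $C_\alpha$ must be isolating and its small stable discs with $\mu \leq 0$ must lie in $M_0$.

The system has level $h$ if those of these discs which have area less than $h$ are immersed discs with embedded boundary. A time $t$ is good if all small stable $J_t$-discs in the $C_\alpha$ are immersed discs of Maslov index one.
\end{defi}

By Gromov compactness all these conditions are open, and every system has some positive level. At a good time we put
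$$W_\alpha(t) = \sum_D (-1)^{m(D)} q^{[D]} \in R(M_\alpha),$$
summing over the small discs in $C_\alpha$. It is unchanged by small perturbations.

\begin{prop}
\label{propsystem}
For any system over $[a,b]$ such that $a$ and $b$ are good, there is $g \in G(M_0)$ such that $W_\alpha(b) = g \, W_\alpha(a)$ for all $\alpha$.
\end{prop}

We only need the case $M_0=M_1=C_1=\tX$, but the proof is an induction on all systems. We may shrink the core to a relatively compact open subset and consider perturbations which agree on it. Any small perturbation of one path extends to such a perturbation of all of them. So we may assume that all the paths satisfy Lemma \ref{lemmageneric}, and good times are then dense.

A {\it wall} is a time $t_0$ at which the core contains a small simple disc $B$ of Maslov index zero. Let $K_B$ be obtained from the source of $B$ by identifying boundary points with the same image. For a simple $J_{t_0}$-disc $D$ of Maslov index one in $C_\alpha$, let $K_D$ be obtained by gluing the source of $D$ to $K_B$ at the crossings of $\partial D$ with $\partial B$.

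Plumbing thin neighborhoods of the two discs gives a model $M_D \to M_\alpha$ which retracts onto $K_D$, and whose surface $\Lambda_D$ is a thin neighborhood of the boundary circles. The preimage of $\partial B$ in $\Lambda_D$ is then just the copy of $\partial B$ in $K_D$. Likewise $K_B$ thickens to a model $M_B \to M_0$. When it is thin enough, $M_B$ is an open subset of $M_D$, and the induced homomorphism $G(M_B) \to G(M_0)$ is compatible with the projection $R(M_D) \to R(M_\alpha)$.

\begin{lemma}
\label{lemmalocal}
Let $t_0$ be a wall. For each $\alpha$ there are finitely many discs $D$ as above and compact neighborhoods $C_D$ of $K_D$ in $M_D$ with the following properties, over a small interval around $t_0$. All the $(M_D,C_D)$ together form a system with core $M_B$. The small stable discs of Maslov index one in the $C_D$ associated with $\alpha$ project bijectively onto those of $C_\alpha$. Moreover, each $C_D$ may be taken inside a neighborhood of $K_D$ prescribed in advance.
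\end{lemma}

{\bf Proof:}

By Lemma \ref{lemmageneric}, the small stable $J_{t_0}$-discs of $M_D$ have only countably many images. So for all but countably many $\delta$, the set of points at distance at most $\delta$ from $K_D$ is isolating at time $t_0$. We take $C_D$ of this form.

For $\delta$ small and $t$ close to $t_0$, projection is injective on the small stable discs of Maslov index one in $C_D$. Otherwise we would have two sequences of distinct lifts of the same maps. Both would converge to stable discs in $K_D$, with the same main component $D$. The two lifts would then agree at some point, hence everywhere.

Let ${\cal S}$ be the compact space of small stable $J_{t_0}$-discs of Maslov index one in $C_\alpha$, and let ${\cal S}_D$ be the set of those which lift to $C_D$. It is open and closed. An element belongs to it if and only if its main component does, since the covers of $B$ attached to a lifted main component lift to $K_B$. As $\delta \to 0$, the set ${\cal S}_D$ decreases to the set of elements with main component $D$.

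Suppose that some disjoint sets ${\cal S}_D$ have been chosen. In their complement, the elements of least area are irreducible, hence immersed and isolated, hence finite in number. We choose for them in turn sets ${\cal S}_D$ disjoint from the previous ones. Only finitely many areas occur, so this ends with a finite partition of ${\cal S}$. By compactness, the resulting bijection persists for $t$ close to $t_0$. Finally, the small stable $J_{t_0}$-discs of Maslov index zero in $C_D$ lie in $K_B$, so a thin $M_B$ is a core. $\square$\\

The boundary of $B$ is two-sided since $\mu(B)$ is even. We co-orient it, and denote by $c_B$ its dual class and by $P_\pm(D)$ the sets of its positive and negative crossings with $\partial D$.

\begin{prop}
\label{propantenna}
Assume that $\partial B$ is embedded and that the $C_D$ are small enough. For every good time $t$ close to $t_0$ there is a sign $\varepsilon(t)$, independent of $D$, such that
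$$W_D(t) = (-1)^{m(D)} q^{[D]} \big( 1+(-1)^{m(B)} q^{[B]} \big)^{|P_{\varepsilon(t)}(D)|}.$$
\end{prop}

{\bf Proof:}

{\it Doubling.} Let $T$ be the antenna obtained by attaching to the source of $D$ a separate copy $B_w$ of the source of $B$ at each crossing $w$. It thickens to a model over $M_D$. Every stable disc of Maslov index one in $K_D$ lifts to $T$. By compactness, the discs to be counted therefore lift to discs lying close to $T$.

Glue a thin neighborhood of $T$ to a copy of itself carrying $-J_t$, using the antiholomorphic involution near the boundary circles. We get an almost-complex manifold $(V,J_t)$ with an antiholomorphic involution. At time $t_0$ it contains embedded real spheres $S_D$ and $S_w$, the doubles of $D$ and $B_w$. Their Chern numbers are $1$ and $0$, so that
$$S_D^2=-1, \quad S_w^2=-2, \quad S_D \cdot S_w=1, \quad S_w \cdot S_{w'}=0 \ \hbox{ for } w \neq w'.$$
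A disc to be counted doubles to a sphere of class $S_D+\sum b_w S_w$, which is simple since $c_1=1$. The adjunction formula gives $\sum b_w(1-b_w) \geq 0$, so that $b_w \in \{0,1\}$. The class is thus $S_Q = S_D+\sum_{w \in Q}S_w$ for a set $Q$ of crossings. Since $S_Q^2=-1$, it contains at most one $J_t$-holomorphic sphere.

{\it Existence.} Embed the path $(J_t)$, near $t_0$, in a family of structures on $V$ parameterized by a ball $\mathbb{B} \subset \C^N$. The nodal sphere $S_D \cup \bigcup_{w \in Q}S_w$ is injective, so we may choose the family large enough for its parameterized linearized operator to be onto. Apply the gluing theorem in $V \times \mathbb{B}$. The nearby stable spheres form a topological manifold of the same dimension as $\mathbb{B}$.

Its projection to $\mathbb{B}$ is injective. Indeed, such a stable sphere has embedded components of classes $S_{Q'}$ and $S_w$, $w \in Q \setminus Q'$. For $w \in Q'$ we have $S_{Q'} \cdot S_w=-1$, so the structure determines $Q'$, and it then determines the components, whose squares are negative. By invariance of domain, the projection is a local homeomorphism.

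Hence for $t$ close to $t_0$ there is a stable $J_t$-sphere close to the nodal one, and its components are real by uniqueness. A component of class $S_w$ would be the double of a disc of Maslov index zero close to $B$. So for good $t$ we get a smooth real sphere $S_Q(t)$. Near each node it has an equation $z_1z_2=\hbox{const}$ in real coordinates. One of its halves lies close to $T$ if and only if all these smoothings respect the orientations of $\partial D$ and $\partial B$. That half is then immersed, of class $[D]+|Q|[B]$ and index $m(D)+|Q|m(B)$.

{\it The side.} Let $S$ be the double of $B$ and let $N$ be a thin tubular neighborhood of $S$. It carries a structure $J_t$ which is the same for all $D$ and $w$. For $w \in Q$, the part $\Gamma$ of $S_Q(t)$ lying in the copy of $N$ around $S_w$ is close to the union of $S$ and of a transverse disc through $w$. Its real part is an arc which crosses the annulus $\R N$ and turns once around it. Following this arc in the direction of the co-orientation, we turn in a direction $\varepsilon \, \partial B$, with $\varepsilon=\pm1$.

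To see that $\varepsilon$ depends only on $t$, choose $w_0 \in \partial B$ on none of the finitely many $\partial D$. Using a real holomorphic chart at $w_0$, plumb $N$ with a neighborhood of the real exceptional curve of the blown-up plane. The existence argument gives a curve $\Gamma_0 \subset N$ of the same kind, attached to $w_0$. Then
$$\Gamma \cdot \Gamma_0 = 0+1+1-2=0,$$
so that $\Gamma$ and $\Gamma_0$ are disjoint. But two arcs which turn around the annulus in opposite directions must meet. Hence $\varepsilon$ is the sign $\varepsilon(t)$ defined by $\Gamma_0$.

The smoothing at $w$ respects the orientations exactly when the arc, followed in the direction of $\partial D$, turns in the direction of $\partial B$. This means that $w \in P_{\varepsilon(t)}(D)$. The discs are thus indexed by the subsets $Q$ of $P_{\varepsilon(t)}(D)$. $\square$

\subsection{Proof of Proposition \ref{propsystem}}

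We prove the proposition for systems of level $h$. If $h \leq A$, we assume it for systems of level $2h$. This is a finite descending induction. After the perturbation made above, it suffices to show that every $t_0$ has a neighborhood in which the conclusion holds for any two good times $a$ and $b$.

If $t_0$ is not a wall, neither are the nearby times. By Lemma \ref{lemmageneric}, the small discs of $C_\alpha$ over $[a,b]$ form a compact one-dimensional manifold. Lemma \ref{lemmacusp} gives $W_\alpha(a)=W_\alpha(b)$.

Let $t_0$ be a wall. By Lemma \ref{lemmalocal}, it is enough to find $g \in G(M_B)$ taking $W_D(a)$ to $W_D(b)$ for all $D$. Suppose first that $\partial B$ is embedded, which is always so if $h>A$. We have $\langle c_B,\partial B \rangle=0$ and $\langle c_B,\partial D \rangle = |P_+(D)|-|P_-(D)|$. By Proposition \ref{propantenna}, we can take
\begin{equation}
\label{eqwall}
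g = \exp \Big( \kappa \log \big(1+(-1)^{m(B)}q^{[B]}\big) \, \partial_{c_B} \Big), \qquad \kappa = \frac{\varepsilon(b)-\varepsilon(a)}{2}.
\end{equation}
It belongs to $G(M_B)$, as one sees from the iterates of the loop $\partial B$.

Suppose now that $\partial B$ is not embedded, so that $B$ has area at least $h$. We build a double cover of $K_D$ from two copies of the sources of $B$ and of $D$. At each crossing of $\partial D$ with $\partial B$, we glue copies with the same number. At each double point of $\partial B$, we glue each branch of the first copy to the other branch of the second. This defines double covers $\varphi : \widehat M_D \to M_D$, all restricting to the same cover $\widehat M_B$ of the core. We denote the deck involution by $\iota$.

The two lifts of $B$ have embedded boundaries, and every other stable $J_{t_0}$-disc of Maslov index zero in the lifted system has area at least $2h$. So this system has level $2h$ near $t_0$. By induction, some $g \in G(\widehat M_B)$ takes $\widehat W_D(a)$ to $\widehat W_D(b)$ for all $D$.

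These series are $\iota$-invariant. Hence $g_1 = g^{-1}\iota(g)$ fixes every $\widehat W_D(a)$, and so does its square root $\exp(\frac12\log g_1)$. Since $\iota(g_1)=g_1^{-1}$, the element $g g_1^{1/2}$ is $\iota$-invariant, and it still takes $\widehat W_D(a)$ to $\widehat W_D(b)$. Write it as $\exp\widehat\xi$, with $\widehat\xi = \sum n_k q^{\beta_k}\partial_{c_{\gamma_k}}$, and put
$$\xi = \frac12 \sum n_k \, q^{\varphi_*\beta_k} \partial_{c_{\varphi \circ \gamma_k}} \in \mathfrak{g}(M_B).$$
We have $\widehat\xi = \frac12(\widehat\xi+\iota\widehat\xi)$ and $\varphi^*c_{\varphi \circ \gamma} = c_\gamma + c_{\iota \circ \gamma}$. It follows that $\varphi_* \circ \widehat\xi = \xi \circ \varphi_*$. Every disc has two lifts, so that $\varphi_*\widehat W_D=2W_D$. We conclude that $W_D(b) = \exp(\xi) W_D(a)$. $\square$

\subsection{Proof of Theorem \ref{theomain}}
\label{subsecproof}

We first work modulo areas greater than some $A_0$. By Lemmas \ref{lemmaapprox} and \ref{lemmapath}, we may assume that the two structures are joined by a path in ${\cal J}(\tX)$ with generic ends. In the orientable case, Lemma \ref{lemmaapprox} is applied in the blow-up at $x_1$. Proposition \ref{propsystem} gives
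\begin{equation}
\label{eqW}
W(1) = \exp(\xi) \, W(0), \qquad \xi \in \mathfrak{g}(\tX),
\end{equation}
for the series $W$ counting the discs of Maslov index one in $\tX$. All multiplicities which occur in (\ref{eqW}) are at least $-1$. So for $A$ large, this identity determines all the terms with $\omega(\deg\beta) \leq A_0$.

From now on $i$ ranges over $1,\dots,r$ if $L$ is not orientable, and over $2,\dots,r$ if it is. The proper transform of $\gamma_i$ is co-oriented and defines a class $a_i \in H^1(\tL;\Z)$, which extends the function $a_i$ of \S\ref{subsectrees}. For suitable orientations of the circles $e_i$ we have $\langle a_i,e_{i'} \rangle=\delta_{ii'}$. Comparing dimensions, every $c \in H^1(\tL;\Q)$ is of the form
\begin{equation}
\label{eqsplit}
c = \pi^*c' + \sum_i \langle c,e_i \rangle \, a_i, \qquad c' \in H^1(L;\Q).
\end{equation}

Let $\mathfrak{m}$ be the span of the $q^d$, $d \in \Sigma_+$, modulo areas greater than $A_0$. It is a finite-dimensional nilpotent algebra, and we put $R_0=\Q \oplus \mathfrak{m}$. We introduce formal variables $v_i$, do not yet impose $\sigma_i^2=\tau_j^2=0$, and substitute
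$$q^\beta \mapsto q^{\deg\beta} \prod_i \sigma_i^{k_i(\beta)} \prod_j \tau_j^{l_j(\beta)} \exp \Big( \sum_i \langle a_i,\partial\beta \rangle v_i \Big).$$
Separating the hemispheres of the $E_i$, we see that $W$ becomes
\begin{equation}
\label{eqPhi}
\Phi = \sum_i \frac{2\cosh v_i}{\sigma_i} + P(v), \qquad P \in R_0[\sigma,\tau][[v]].
\end{equation}
Modulo $\mathfrak{m}$, the series $P$ is even in $v$, since only the hemispheres over $x_1$ in the orientable case can contribute. The critical point equations $2\sinh v_i = -\sigma_i \, \partial P/\partial v_i$ therefore have a unique solution $v^*$ with $v^*_i \in \sigma_i \mathfrak{m}[\tau][[\sigma]]$, obtained by iteration. Put
$$\Phi^{crit} = \Phi(v^*) - \sum_i \frac{2}{\sigma_i} \in R_0[\tau][[\sigma]].$$

We claim that $\Phi^{crit}$ reduces to $F$ modulo the $\sigma_i^2$ and $\tau_j^2$. Since $\sigma_i$ divides $v_i^*$, we may replace $2(\cosh v_i-1)/\sigma_i$ by $v_i^2/\sigma_i$ for this purpose. The critical value of $\sum v_i^2/\sigma_i+P(v)$ is given by the usual sum over trees, with a derivative of $P$ at $v=0$ at each vertex and a factor $-\sigma_i/2$ on each edge labelled $i$. Each differentiation in $v_i$ multiplies the term of a disc $D$ by $a_i(D)$. Keeping the terms of degree at most one in each $\sigma_i$ and $\tau_j$ gives the definition of $F$.

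We now follow $\Phi^{crit}$ along (\ref{eqW}). A generator $q^\beta\partial_c$ of $\mathfrak{g}(\tX)$ with $\langle c,e_i \rangle \neq 0$ has $k_i(\beta) \geq 1$. By (\ref{eqsplit}), $\xi$ therefore becomes
$$\xi = \sum_k f_k \partial_{c_k} + \sum_i \sigma_i \xi_i \frac{\partial}{\partial v_i}, \qquad f_k,\xi_i \in \mathfrak{m}[\sigma,\tau][[v]],$$
where $(c_k)$ is a basis of $H^1(L;\Q)$. So $\Phi_\theta=\exp(\theta\xi)\Phi$ keeps the form (\ref{eqPhi}). Let $v^*_\theta$ be its critical point. The derivatives of $\Phi_\theta$ in $v$ vanish there, so that
$$\frac{d}{d\theta}\Phi_\theta^{crit} = (\xi\Phi_\theta)(v_\theta^*) = \sum_k f_k(v_\theta^*) \, (\partial_{c_k}\Phi_\theta)(v^*_\theta) = \sum_k f_k(v_\theta^*) \, \partial_{c_k}\Phi_\theta^{crit}.$$
Modulo the $\sigma_i^2$ and $\tau_j^2$, the right-hand side is given by a polynomial path in the finite-dimensional nilpotent Lie algebra
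$$\mathfrak{h}(A_0) = \mathfrak{m}[\sigma,\tau]/(\sigma_i^2,\tau_j^2) \otimes H^1(L;\Q).$$
Integrating from $0$ to $1$, we find an element of $\exp\mathfrak{h}(A_0)$ which takes one series $F$ to the other.

Another choice of co-oriented loops replaces $a_i$ by $\pm a_i+\pi^*c'_i$. The sign is absorbed by $v_i \mapsto -v_i$. The rest replaces $\Phi$ by $\exp(\sum v_i\partial_{c'_i})\Phi$. The same computation applies, because the $v_i^*$ have coefficients in $\mathfrak{m}$.

It remains to let $A_0$ tend to infinity, recalling that $\Sigma_+$ does not depend on it. The elements of $\exp\mathfrak{h}(A_0)$ which take one series to the other form a non-empty coset of the exponential of a Lie subalgebra. As $A_1$ increases, the images in $\exp\mathfrak{h}(A_0)$ of the cosets associated with $A_1$ form a decreasing family of such cosets. This family stabilizes by dimension. The inverse limit is therefore non-empty, and any of its elements is the required change of variables. $\square$

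\subsection{The uncorrected count}
\label{subsecnaive}

We finally prove the three parts of Theorem \ref{theonaive}.\\

{\bf Proof of 1):}

By Lemmas \ref{lemmaapprox} and \ref{lemmapath} we may use (\ref{eqW}). The number $N^1_d$ is the sum of the coefficients of $W$ in degree $d$ with all multiplicities equal to one. Since $L$ is orientable, $2e_1=0$ in $H_1(\tL;\Z)$, so that $\xi$ kills the two hemispheres. All the other terms of $W$ have $k_1$ odd and positive. Hence the part of $W$ with $k_1=1$ is only affected by the generators $q^\beta\partial_{c_\gamma}$ with $k_1(\beta)=0$. For these, $\gamma$ lies in the orientable surface $L \setminus \{x_1\}$, and
$$\langle c_\gamma,\partial\beta' \rangle = \pm \, (\partial\deg\beta) \circ (\partial\deg\beta').$$
This vanishes when $\partial\deg(\beta+\beta')=0$. So these generators never produce a term of degree $d$. $\square$\\

{\bf Proof of 2):}

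Let $X = \{z_1^2+z_2^2+z_3^2=z_0^2\} \subset \C P^3$, with its complex structure, and let $L$ be its real locus. Denote by $H$ the class of a plane section. The group $H_2(X,L;\Z) \cong \Z$ is generated by one half of a real plane section, of Maslov index four. Let $d$ be twice this generator, $r=3$ and $s=2$.

Take first $y_2=\overline y_1$. Choose $x_1,x_2,x_3$ such that the planes spanned by $y_1,\overline y_1,x_i$ cut out three distinct smooth conics $C_i$. A stable disc of class $d$ through the five points would double to an effective divisor of class $2H$, containing the $x_i$ and of multiplicity at least two at both $y_1$ and $\overline y_1$. Since $2H \cdot C_i=4<5$, this divisor would contain $C_1+C_2+C_3$, of class $3H$, which is impossible. By Gromov compactness, there is no disc at all for nearby points and structures. So $N^3_d=0$ on an open set of choices.

Now take a generic configuration $(\ux,y_1,y_2)$ in this open set, keeping the complex structure. The curves of class $2H$ through $\ux,y_1,\overline y_1,y_2,\overline y_2$ form a real pencil with eight base points, four of which are real. Its singular members are irreducible and have one node. We argue with the Euler characteristic, as in \cite{DegKha}. The sphere blown up at four points has Euler characteristic $-2$. A real member contributes $0$ to it if it is smooth, $1$ if its node is solitary and $-1$ otherwise. So the real rational members, counted with the sign $-1$ when the node is solitary and $+1$ otherwise, add up to $2$.

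Each of them has exactly one half through $y_1$. This half contains $y_2$ or $\overline y_2$, and $(-1)^m$ is the sign just described. Thus
$$N^3_d(\ux,(y_1,y_2)) + N^3_d(\ux,(y_1,\overline y_2)) = 2.$$
The first term vanishes, so the second one equals $2$. The complex structure is regular for these generic points, so this value persists for nearby choices. $\square$\\

By Proposition \ref{propreal}, the corrected invariant in this example is $1$.\\

{\bf Proof of 3):}

Let $B_0$ be the graph of the identity over the closed upper half of $\C P^1$, and let $D_0$ be the graph of $z \mapsto z^r$ over the lower half. Their Maslov indices are $4$ and $2r+2$. Since $r$ is odd, the class $d=[B_0]+[D_0]$ satisfies $\partial d=0$. The two boundaries cross transversally at the origin.

Choose $x_1,x_2 \in \partial B_0$ close to the origin and on either side of it, and $y_1$ in the interior of $B_0$, off $D_0$. Choose $x_3,\dots,x_r$ and $(r+3)/2$ interior points $y_2,\dots,y_s$ on $D_0 \setminus B_0$. Then $r+2s=\mu(d)-1$. The doubles of $B_0$ and $D_0$ are smooth curves of squares $2$ and $2r$. Hence $B_0$ is the only stable disc in its class through $x_2,y_1$, and $D_0$ is the only one in its class through $x_3,\dots,x_r,y_2,\dots,y_s$. For $J$ close to the complex structure, they deform to unique discs $B_J$ and $D_J$.

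By transversality of the evaluation map, there are generic structures in ${\cal J}(\tX)$, close to the complex one, for which $\partial B_J$ passes on either side of $x_1$. Join them by a short generic path. At one of the finitely many times when $\partial B_J$ contains $x_1$, it changes side. This time is a wall, whose disc $B$ is the proper transform of $B_J$ and has embedded boundary.

The class of the proper transform of $B_J$ changes across this wall, its boundary changing by $\pm 2e_1$, which pairs non-trivially with $c_B$. So $W$ changes, and $\kappa \neq 0$ in (\ref{eqwall}). We have $l_1(B)=1$, and $l_1 \geq 0$ on all terms of $W$. Hence only the term of (\ref{eqwall}) which is linear in $q^{[B]}$ affects $N^r_d$, and only through the disc $D_J$. The jump of $N^r_d$ is therefore $\pm\langle c_B,\partial D_J \rangle$.

Relative to an orientation of $L$, the co-orientation of $\partial B$ in $\tL$ switches at $x_1$ and at $x_2$. The ordinary intersection number of $\partial B_0$ and $\partial D_0$ is zero, and the short arc from $x_1$ to $x_2$ contains exactly one crossing. So $\langle c_B,\partial D_J \rangle=\pm2$, and $N_d^r$ jumps by $\pm2$. $\square$

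\end{document}
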